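# Sharp superconvergence and local limit theorems on Wiener chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normalized element $F$ of the $m$-th Wiener chaos, with fourth cumulant $\kappa$, satisfies
$$|\mathbb Ee^{itF}|\le(1+\kappa t^2)^{-1/(6^m\kappa)}\qquad\text{for all }t\in\mathbb R .$$
Thus $F$ is as regular as a chi-square variable with of order $1/\kappa$ degrees of freedom, and this order is optimal. We deduce a local limit theorem with relative error on the optimal range, and exact asymptotics for entropy and Fisher information. Without assuming any closeness to the normal law, we also show that a Gaussian polynomial can be Malliavin degenerate only if its leading part is close to a short sum of products. The number of products is linear in the order of the negative moment, which is optimal.

## 1. Introduction

Throughout, $m\ge2$. We write $\mathcal W_m$ for the $m$-th Wiener chaos over a real separable Hilbert space $\mathfrak H$, $\mathcal W_{\le m}$ for the sum of the chaoses of order at most $m$, and $D$ for the Malliavin derivative. If $F\in\mathcal W_{\le m}$ has $m$-th component $I_m(f)$ with $f$ symmetric, we call $f$ its *top kernel*; then $D^mF=m!f$. Euclidean and Hilbert–Schmidt norms are written $|\cdot|$. The standard normal variable $N$ has density $\phi$, the $H_j$ are the Hermite polynomials, and $\langle x\rangle=1+|x|$.

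### 1.1 Previous results

Let $F\in\mathcal W_m$ have variance $1$, density $\rho$ and cumulants $\kappa_j$. Put $\kappa=\kappa_4>0$ and $M=\max(|\kappa_3|,\kappa)$.

* **Superconvergence.** Herry, Malicet and Poly [HMP] proved that for each $k$ there are $\alpha_k,C_k>0$ such that $\kappa<\alpha_k$ implies $\|\rho-\phi\|_{C^k}\le C_k\sqrt\kappa$. They asked for explicit $\alpha_k$ and $C_k$, and for results with unbounded degree.
* **Optimal rates.** Building on [HMP], Ebina, Nourdin and Peccati [ENP] showed that the optimal rate in each fixed Sobolev norm is $M$, along an unspecified tail of a convergent sequence. Chen, Chen and Liu [CCL] extended this to vectors. Mansanarez, Poly and Swan [MPS] obtained Edgeworth expansions in total variation. These results concern absolute errors.
* **Relative errors.** These have been studied for tail probabilities. After Schulte and Thäle [ST], Fang and Koike [FK] obtained $\mathbb P(F>x)\sim\mathbb P(N>x)$ for $0\le x=o(\kappa^{-1/(4m)})$.
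* **Information.** The relative entropy is $O(\kappa|\log\kappa|)$ by [NPS]. The relative Fisher information, and hence the relative entropy, is $O(\kappa)$ by [NN] combined with [HMP].
* **Away from the normal law.** Nondegeneracy is known for particular families, such as Hermite processes [Mo]. In general, Kane [K, §3.2] proved the following. If $F\in\mathcal W_{\le m}$, $\|F\|_2\le1$ and $\mathbb P(|DF|<\varepsilon)>\varepsilon^q$, then, modulo lower-order terms, $F$ is $O(\varepsilon^{1-c})$-close to a sum of $O(1)$ products of polynomials of smaller degree. The constants depend on $m,q,c$ and are stated to be at worst iterated exponentials.

### 1.2 New results

**Theorem 1.** *Let $F\in\mathcal W_{\le m}$, and suppose that its $m$-th chaos component has variance $1$ and fourth cumulant $\kappa$. Then*
$$|\mathbb Ee^{itF}|\le(1+\kappa t^2)^{-1/(6^m\kappa)}\qquad(t\in\mathbb R),\tag{1}$$
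$$\big\|\,m/|DF|^2\big\|_{L^q}\le6^m\qquad\text{for all integers }1\le q\le\frac1{2\cdot6^m\kappa}.\tag{2}$$
*Moreover, let $F_n\in\mathcal W_{m_n}$ have variance $1$, with $\kappa_4(F_n)\to0$ and $m_n=o(|\log\kappa_4(F_n)|)$. Then $\rho_{F_n}^{(k)}\to\phi^{(k)}$ uniformly, for every $k$.*

**Theorem 2.** *There are $\kappa_0,c,C>0$, depending only on $m$, with the following property. Let $F\in\mathcal W_m$ have variance $1$ and $\kappa\le\kappa_0$, and put*
$$\Lambda=\min\{\kappa^{-1/(4m-4)},\,|\kappa_3|^{-1/3}\}.$$

*(a) For every integer $0\le k\le c/\kappa$, we have $\rho\in C^k$ and*
$$\|\rho^{(k)}-\phi^{(k)}\|_\infty\le C^{k+1}\sqrt{k!}\,M .$$

*(b) For $|x|\le c\Lambda$,*
$$\frac{\rho(x)}{\phi(x)}=1+\frac{\kappa_3}6H_3(x)+\frac{\kappa}{24}H_4(x)+O\big(\kappa_3^2\langle x\rangle^6+\kappa^{5/4}\langle x\rangle^5\big).$$
*For $0\le x\le c\Lambda$,*
$$\frac{\mathbb P(F>x)}{\mathbb P(N>x)}=1+O\big(|\kappa_3|\langle x\rangle^3+\kappa\langle x\rangle^4\big).$$

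*(c) The relative entropy and the relative Fisher information satisfy*
$$\int\rho\log\frac\rho\phi=\frac{\kappa_3^2}{12}+\frac{\kappa^2}{48}+O(\kappa^{1/4}M^2),\qquad
\int\Big(\frac{\rho'}\rho+x\Big)^2\rho=\frac{\kappa_3^2}2+\frac{\kappa^2}6+O(\kappa^{1/4}M^2).$$

*The implied constants depend only on $m$.*

Since $|\kappa_3|\le C\sqrt\kappa$, we have $\Lambda=\kappa^{-1/(4m-4)}$ when $m\ge3$ and $\kappa$ is small. Part (a) answers the first question of [HMP], with the optimal threshold $\alpha_k\asymp1/k$ and the optimal rate $M$.

We now drop all closeness to the normal law. Call a tensor *split* if it equals $u\otimes v$, where $u$ and $v$ occupy complementary nonempty sets of slots. Let $d_r(f)$ be the distance from $f$ to the set of sums of $r$ split tensors, that is, to partition rank at most $r$. Modulo lower-order terms, the $L^2$ distance from $F$ to sums of $r$ products of polynomials of smaller degree is at most $\sqrt{m!}\,d_r(f)$.

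**Theorem 3.** *For every $F\in\mathcal W_{\le m}$ with top kernel $f$, and every integer $q\ge1$,*
$$\big\|\,|DF|^{-1}\big\|_{L^q}\le\frac{(44mq)^{m^2}}{d_r(f)},\qquad r=2^{m+2}mq .$$

Compared with Kane's estimate, the rank is linear in $q$, there is no loss $\varepsilon^{-c}$, and the size of $F$ plays no role.

Say that random vectors $F_n$ *superconverge* if they converge in law to a Schwartz density $\rho$ and, for every $k$, their densities $\rho_n$ are eventually $C^k$, with $\langle x\rangle^k\partial^\alpha(\rho_n-\rho)\to0$ uniformly for $|\alpha|\le k$.

**Corollary 4.** *(i) Let $F_n\in(\mathcal W_{\le m})^d$, with top kernels $f_n^1,\dots,f_n^d$, converge in law to any limit. If*
$$\liminf_n\ \min_{|\theta|=1}d_r\Big(\sum_i\theta_if_n^i\Big)>0\quad\text{for every }r,$$
*then $F_n$ superconverges.*

*(ii) Let $F_n=g_n(X_1,\dots,X_m)$ be multilinear forms in independent standard Gaussian vectors of arbitrary dimensions, converging in law. The following are equivalent: the limit has a $C^\infty$ density; $\liminf_nd_r(g_n)>0$ for every $r$; $F_n$ superconverges.*

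The qualitative statement (i) could also be derived from Kane's estimate. The converse in (ii) uses the method of Theorem 1.

Section 6 shows that the orders $1/\kappa$, $\kappa^{-1/(4m-4)}$ and $r\asymp q$ are optimal. We do not claim optimality for the dependence on $m$ or for the prefactor in Theorem 3.

### 1.3 Standard facts

We use hypercontractivity, and the fact that tight sequences in $\mathcal W_{\le m}$ are bounded in all Malliavin–Sobolev norms. If $I_m(f)$ has variance $1$ and $g=\sqrt{m!}\,f$, then $|g|=1$, and [NP, Lemma 5.2.4] gives
$$\sum_{l=1}^{m-1}\binom ml^2|g\otimes_lg|^2\le\kappa,\qquad 3\operatorname{Var}\big(|DI_m(f)|^2/m\big)\le\kappa.\tag{3}$$

It suffices to prove (1), (2) and Theorem 3 for polynomials on $\mathbb R^n$. Indeed, the conditional expectations of $F$ on the first $n$ coordinates converge to $F$ in all Sobolev norms, and their top kernels converge to $f$. One passes to the limit using Fatou's lemma and the fact that $d_r$ is $1$-Lipschitz.

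## 2. Proof of Theorem 1

A correlation inequality gives Gaussian decay up to the frequency $\kappa^{-1/2}$. After complexification, the logarithmic rate of decay is monotone, so the decay continues at all higher frequencies.

Let $g\in(\mathbb R^n)^{\otimes m}$, not necessarily symmetric, and extend it complex-multilinearly. Inserting $m-1$ vectors into $g$ leaves a vector. Let $X_j,Y_j$ be independent standard Gaussian vectors and $Z_j=(X_j+iY_j)/\sqrt2$. For $s\ge0$ put
$$L_{\mathbb R}(s)=\mathbb Ee^{-s|g(X_1,\dots,X_{m-1})|^2},\qquad Q=|g(Z_1,\dots,Z_{m-1})|^2,\qquad L(s)=\mathbb Ee^{-sQ}.$$
Write $\mathbb E_s[\,\cdot\,]=\mathbb E[\,\cdot\,e^{-sQ}]/L(s)$ and $\psi(s)=s\,\mathbb E_sQ$. Then
$$-\log L(s)=\int_0^s\psi(u)\,\frac{du}u,\qquad \mathbb Ee^{itg(X_1,\dots,X_m)}=L_{\mathbb R}(t^2/2).\tag{4}$$

Call a bounded function of several vector variables *separately Gaussian* if, in each variable with the others fixed, it has the form $ae^{-\langle Ax,x\rangle}$ with $a>0$ and $A\ge0$. This class is closed under products. The next lemma is a Gaussian analogue of a positivity argument of Lovett [L].

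**Lemma 2.1.** *Let $u$ be separately Gaussian, and evaluate all functions at independent centered Gaussian vectors. If $v$ is separately Gaussian, then $\mathbb E[uv]\ge\mathbb Eu\,\mathbb Ev$. If $v\ge0$ is convex in each vector variable, then $\mathbb E[uv]\le\mathbb Eu\,\mathbb Ev$.*

*Proof.* With one vector variable, weighting by $u/\mathbb Eu$ gives a centered Gaussian law with a smaller covariance $\Sigma$. This decreases the mean of a convex function, by Jensen's inequality. It increases the mean of $e^{-\langle Ax,x\rangle}$, which is $\det(I+2A^{1/2}\Sigma A^{1/2})^{-1/2}$. In general, replace the arguments of $v$ by independent copies one at a time, applying the one-variable case conditionally. ∎

**Lemma 2.2.** $L_{\mathbb R}(s)^{2^{m-1}}\le L(s)\le L_{\mathbb R}(2^{1-m}s)$.

*Proof.* Expanding the $Z_j$ and using Cauchy–Schwarz gives $Q\le\sum|g(W_1,\dots,W_{m-1})|^2$, where the sum is over the $2^{m-1}$ choices $W_j\in\{X_j,Y_j\}$. Each $e^{-s|g(W)|^2}$ is separately Gaussian in the pairs $(X_j,Y_j)$. Lemma 2.1 gives the lower bound.

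Next, $L(s)=\mathbb E\exp\big(2i\sqrt s\operatorname{Re}g(Z_1,\dots,Z_m)\big)$. The phase is real-linear in each pair $(X_j,Y_j)$, and
$$\mathbb Ee^{i\langle a,X_j\rangle+i\langle b,Y_j\rangle}\le\mathbb Ee^{i\langle a,X_j\rangle}.$$
So setting $Y_1,\dots,Y_m$ to zero, one at a time, increases the expectation. The final expression is $L_{\mathbb R}(2^{1-m}s)$. ∎

**Lemma 2.3.** *The function $\psi$ is nondecreasing.*

*Proof.* We use Berndtsson's complex Prékopa theorem [B, Theorem 1.2]. It states that if $\Phi(\tau,z)$ is plurisubharmonic on $\mathbb C\times\mathbb C^p$ and invariant under $z\mapsto e^{i\theta}z$, then $-\log\int e^{-\Phi(\tau,z)}dz$ is subharmonic in $\tau$. Apply it to
$$\Phi(\tau,z)=\sum_j|z_j|^2+|e^\tau g(z_1,\dots,z_{m-1})|^2 .$$
This function has the required invariance, and it is plurisubharmonic as a sum of squared moduli of holomorphic functions. Thus $-\log L(e^{2\operatorname{Re}\tau})$ is subharmonic, hence convex in $\operatorname{Re}\tau$. Its derivative in $\operatorname{Re}\tau$ is $2\psi(e^{2\operatorname{Re}\tau})$. ∎

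The next estimate is modeled on Janson's inequality [J].

**Lemma 2.4.** *If $g$ is as in (3), then $\mathbb E_sQ\ge1-\kappa s$.*

*Proof.* For $1\le j\le m-1$, write $Q=Z_j^*A_jZ_j$, where $A_j\ge0$ depends only on the other $Z_i$. Define, with the original Gaussian measure,
$$Q_j=\mathbb E[Q\mid Z_1,\dots,Z_j],\qquad B_j=\mathbb E[A_j\mid Z_1,\dots,Z_{j-1}].$$
Then $Q_0=1$, $Q_{m-1}=Q$, $Q_j=Z_j^*B_jZ_j$ and $Q_{j-1}=\operatorname{tr}B_j$.

Under $\mathbb E_s$, given the other variables, $Z_j$ is a centered complex Gaussian vector with covariance $(I+sA_j)^{-1}\ge I-sA_j$. Hence
$$\mathbb E_sQ_j\ge\mathbb E_sQ_{j-1}-s\,\mathbb E_s\operatorname{tr}(A_jB_j)\ge\mathbb E_sQ_{j-1}-\frac s2\,\mathbb E_s\big[\operatorname{tr}A_j^2+\operatorname{tr}B_j^2\big].$$

Both $A_j$ and $B_j$ have the form $G^*G$, where the matrix $G$ is obtained from $g$ by inserting some of the $Z_i$ and flattening. So both traces are fourth powers of Schatten $4$-norms, and are convex in each $Z_i$. By Lemma 2.1 we may replace $\mathbb E_s$ by $\mathbb E$ in the last term. Jensen's inequality gives $\mathbb E\operatorname{tr}B_j^2\le\mathbb E\operatorname{tr}A_j^2$.

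To compute $\mathbb E\operatorname{tr}A_j^2$, apply the complex Wick formula. Each of the $m-2$ inserted vectors has two possible pairings, and the symmetry of $g$ gives
$$\mathbb E\operatorname{tr}A_j^2=\sum_{l=1}^{m-1}\binom{m-2}{l-1}|g\otimes_lg|^2 .$$
Now sum over $j$, and use (3) together with $(m-1)\binom{m-2}{l-1}=l\binom{m-1}l\le\binom ml^2$. ∎

**Proof of (1).** Lemma 2.4 gives $\psi(s)\ge s/2$ for $s\le1/(2\kappa)$. By Lemma 2.3, for all $s$,
$$\psi(s)\ge\frac12\min\Big(s,\frac1{2\kappa}\Big)\ge\frac{s/2}{1+2\kappa s}.$$
By (4),
$$L(s)\le(1+2\kappa s)^{-1/(4\kappa)}.\tag{5}$$

We now use Weyl differencing. Write the argument of $F$ as $m^{-1/2}(X_1+\dots+X_m)$, and apply Cauchy–Schwarz once in each $X_j$. With independent copies $X_j^0,X_j^1$, this gives
$$|\mathbb Ee^{itF}|^{2^m}\le\mathbb E\exp\Big(it\sum_{\omega\in\{0,1\}^m}(-1)^{\omega_1+\dots+\omega_m}F\Big(m^{-1/2}\sum_jX_j^{\omega_j}\Big)\Big).$$
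Since $F$ has degree $m$, the alternating sum equals $m^{-m/2}D^mF(X_1^0-X_1^1,\dots,X_m^0-X_m^1)$. It has the law of $\alpha\,g(X_1,\dots,X_m)$, where $\alpha^2=m!(2/m)^m$. By (4), Lemma 2.2 and (5),
$$|\mathbb Ee^{itF}|\le(1+\alpha^2\kappa t^2)^{-1/(2\cdot4^m\kappa)}.$$
Put $\beta=2(2/3)^m$. Then $\alpha^2\ge\beta$ and $\beta\le1$, so $1+\alpha^2u\ge(1+u)^\beta$ for $u\ge0$. This proves (1).

**Proof of (2).** Following an idea of [HMP], consider $m^{-1/2}\langle DF(X),Y\rangle$, with $Y$ an independent copy of $X$. By (3), its $m$-th chaos component has variance $1$ and fourth cumulant at most $\kappa$. The right side of (1) increases with $\kappa$. So, with $\Gamma=|DF|^2/m$ and $a=1/(6^m\kappa)$, inequality (1) gives $\mathbb Ee^{-s\Gamma}\le(1+2\kappa s)^{-a}$. For integers $1\le q\le a/2$,
$$\mathbb E\Gamma^{-q}\le\frac1{(q-1)!}\int_0^\infty\frac{s^{q-1}\,ds}{(1+2\kappa s)^a}=\frac{(2\kappa)^{-q}}{(a-1)\cdots(a-q)}\le6^{mq}.$$

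**Growing degree.** Put $w_b(t)=(1+\kappa t^2)^{-b/\kappa}$, so that $w_b(t)\ge e^{-bt^2}$. We record two bounds:
$$w_b(t)\le e^{-bT^2/4}w_{b/2}(t)\qquad\text{if }|t|\ge T\ge0\text{ and }\kappa T^2\le1,\tag{6}$$
$$\int|t|^kw_b(t)\,dt\le\pi\Big(\frac{k+1}b\Big)^{(k+1)/2}\qquad\text{if }k+1\le b/\kappa.\tag{7}$$
The first follows from $\log(1+u)\ge u/2$ on $[0,1]$. The second follows from $w_b(t)\le(1+bt^2/(k+1))^{-k-1}$ by rescaling.

For $F\in\mathcal W_m$, the total variation bound [NP, Theorem 5.2.6] gives $|\mathbb Ee^{itF}-e^{-t^2/2}|\le3\sqrt\kappa$, uniformly in $m$. Use this for $|t|\le T=\kappa^{-1/(4k+4)}$. For $|t|>T$, use (1), (6) and (7) with $b=6^{-m}=\kappa^{o(1)}$. We obtain $\int|t|^k|\mathbb Ee^{itF_n}-e^{-t^2/2}|\,dt\to0$, and Fourier inversion finishes the proof of Theorem 1. ∎

## 3. Proof of Theorem 2

Put $\varepsilon=\kappa^{1/4}$. Constants in this section depend only on $m$ and may change from line to line. We first sharpen the cumulant bound of [ST], using cycle covers in place of matchings.

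**Lemma 3.1.** *We have $|\kappa_3|\le C\varepsilon^2$, and $|\kappa_j|\le\big((ej)^{m/2}\varepsilon\big)^j$ for $j\ge4$.*

*Proof.* By the diagram formula [PT], $m!^{j/2}\kappa_j$ is a sum of at most $(jm)^{jm/2}$ terms. Each term is the full contraction of $j$ copies of $g$ along a connected, loopless, $m$-regular multigraph. Since $m!\ge(m/e)^m$, it suffices to bound each term by $\varepsilon^j$, or by $\varepsilon^2$ when $j=3$.

Partition the vertices into blocks, and contract the edges inside each block. By Cauchy–Schwarz, the term is at most the product of the norms of the resulting tensors. We use two kinds of block.

* Two adjacent vertices share between $1$ and $m-1$ edges, by connectedness. By (3), their block has norm at most $\varepsilon^2$.
* Add to such a pair a third vertex, adjacent both to the pair and to a vertex outside the triple. This applies a nontrivial flattening of $g$ to the tensor of the pair. Its operator norm is at most $|g\otimes_lg|^{1/2}\le\varepsilon$, for the appropriate $l$. So the triple has norm at most $\varepsilon^3$.

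For $j=3$, use a pair and a single vertex. Now let $j\ge4$. The adjacency matrix has zero diagonal, and all its row and column sums equal $m$. By Hall's theorem, there is a permutation sending every vertex to a neighbor. Its even cycles split into pairs. An odd cycle of length at least $5$ splits into pairs and one triple of the above kind. A $3$-cycle is itself such a triple, because some edge leaves it. The product of the block norms is therefore at most $\varepsilon^j$. ∎

### 3.1 A substitute for the moment generating function

For $m\ge3$, $F$ has no moment generating function near the origin. We truncate the cumulant series, as in the method of cumulants [SS].

Let $C_0=e^{m/2+1}$ and $\theta=1/(2C_0)$. Let $J$ be the largest even integer at most $\theta^2\Lambda^2$, and put
$$R=\sqrt J,\qquad T=R/e^2,\qquad K(z)=\sum_{j=3}^J\frac{\kappa_j}{j!}z^j,\qquad\Psi(z)=e^{z^2/2+K(z)}.$$
Since $\Lambda\ge c\kappa^{-1/(4m)}$, taking $\kappa_0$ small makes $J$ large, with $R\asymp\Lambda$. For each fixed $c>0$ we have $e^{-cJ}=O(\kappa^{10})$. Also $\kappa T^2\le1$ and $\varepsilon R\le1$.

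For $|z|\le R$ and $4\le j\le J$, Lemma 3.1 gives
$$\frac{|\kappa_jz^j|}{j!}\le\big(C_0j^{m/2-1}\varepsilon|z|\big)^j,\qquad C_0j^{m/2-1}\varepsilon|z|\le C_0\varepsilon R^{m-1}\le\frac12 .$$
Also $|\kappa_3z^3|\le\theta^3$, so $|K(z)|\le1$. The terms with $j\ge5$ contribute at most
$$\sum_{j\ge5}\big(C_0j^{m/2-1}\varepsilon|z|\big)^5\,2^{5-j}\le C\varepsilon^5|z|^5 .$$
Therefore, for $|z|\le R$,
$$e^{K(z)}=1+\frac{\kappa_3}6z^3+\frac\kappa{24}z^4+O\big(\kappa_3^2|z|^6+\varepsilon^5|z|^5\big)=1+O\big(M\langle z\rangle^4\big).\tag{8}$$

Write $\Psi(z)=\sum b_jz^j$. By the definition of cumulants, $b_j=\mathbb EF^j/j!$ for $j\le J$. Cauchy's estimate on $|z|=R$ gives $|b_j|\le e^JR^{-j}$ for all $j$. Put $\chi(t)=\mathbb Ee^{itF}$. Since $J$ is even, Taylor's formula gives
$$|\chi(t)-\Psi(it)|\le b_J|t|^J+\sum_{j\ge J}|b_j||t|^j\le3e^{-J}\qquad(|t|\le T).\tag{9}$$
Theorem 1 and (6) control all other frequencies:
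$$|\chi(t)|+e^{-t^2/2}\le2e^{-cJ}w_c(t)\qquad(|t|\ge T).\tag{10}$$

For even $j\le J$, Cauchy's estimate on $|z|=\sqrt j$ gives $\mathbb EF^j\le e(ej)^{j/2}$. Markov's inequality, with the largest even $j\le y^2/e^3$, then yields
$$\mathbb P(|F|>y)\le Ce^{-cy^2}\qquad(0\le y\le R).\tag{11}$$

### 3.2 Proof of (a)

By (8), (9) and (10), $|\chi(t)-e^{-t^2/2}|\le CMw_c(t)$ for every real $t$. For $|t|\le T$ we used $e^{-J}\le e^{-J/2}e^{-t^2/2}$. Fourier inversion and (7) give (a).

### 3.3 Proof of (b)

Let $k\in\{0,1\}$ and $|x|\le T$. By Fourier inversion, (9) and (10),
$$(-1)^k\rho^{(k)}(x)=\frac1{2\pi i}\int_{-iT}^{iT}z^ke^{-zx}\Psi(z)\,dz+O(e^{-cJ}).$$
Move the segment of integration to $[x-iT,x+iT]$. The rectangle involved lies in $|z|\le R$, and on its horizontal sides $\operatorname{Re}(z^2/2-zx)\le-T^2/2$. On the new segment, $z=x+iu$ and $z^2/2-zx=-(x^2+u^2)/2$. Thus, for some $c_1>0$,
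$$(-1)^k\rho^{(k)}(x)=\phi(x)\,\mathbb E\big[(x+iN)^ke^{K(x+iN)};\,|N|\le T\big]+O(e^{-c_1J}).$$
If also $x^2\le c_1J$, the error term is $O(\kappa^{10}\phi(x))$.

Insert (8). Removing the restriction $|N|\le T$ from the polynomial terms costs $O(e^{-cJ})$, and $\mathbb E(x+iN)^j=H_j(x)$. Hence, for $|x|\le x_0:=c_2\Lambda$ with $c_2$ small,
$$\frac{(-1)^k\rho^{(k)}}{\phi}=H_k+\frac{\kappa_3}6H_{k+3}+\frac\kappa{24}H_{k+4}+O\big(\kappa_3^2\langle x\rangle^{6+k}+\varepsilon^5\langle x\rangle^{5+k}\big).\tag{12}$$
The case $k=0$ is the density statement. Decreasing $c_2$ and then $\kappa_0$, we also find that $h=\rho/\phi$ satisfies
$$|h(x)-1|\le C\big(|\kappa_3|\langle x\rangle^3+\kappa\langle x\rangle^4\big)\le\tfrac12\qquad(|x|\le x_0).\tag{13}$$

For $0\le x\le x_0$, (11) gives
$$\mathbb P(F>x)-\mathbb P(N>x)=\int_x^{x_0}(h-1)\phi+O(e^{-cx_0^2}).$$
Bound the integral using (13) and $\int_x^\infty\langle y\rangle^j\phi(y)\,dy\le C\langle x\rangle^j\,\mathbb P(N>x)$ for $j=3,4$. The last term is $O(\kappa\,\mathbb P(N>x))$ when $x$ is at most a small multiple of $x_0$. This proves (b).

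### 3.4 Proof of (c)

The two quantities are $\int(h\log h-h+1)\phi$ and $\int(h'^2/h)\phi$. Let $u=\kappa_3H_3/6+\kappa H_4/24$. On $[-x_0,x_0]$, (12) and the identity $xH_j-H_{j+1}=H_j'$ give
$$h=1+u+O(\varepsilon M\langle x\rangle^6),\qquad h'=u'+O(\varepsilon M\langle x\rangle^7).$$
Together with (13), this yields
$$h\log h-h+1=\tfrac12u^2+O(\varepsilon M^2\langle x\rangle^{18}),\qquad h'^2/h=u'^2+O(\varepsilon M^2\langle x\rangle^{18}).$$
The integrals $\frac12\int u^2\phi$ and $\int u'^2\phi$ over $\mathbb R$ are the main terms in (c). It remains to show that the region $|x|>x_0$ contributes $O(e^{-cJ})$ to the two quantities.

By (a), $\rho$ is bounded, so $0\le(h\log h-h+1)\phi\le C\langle x\rangle^2\rho+\phi$. Cauchy–Schwarz and (11) settle the entropy.

For the Fisher information, integration by parts gives $(\rho'/\rho)(F)=-\mathbb E[\delta(DF/|DF|^2)\mid F]$, where $\delta$ is the divergence. Moreover
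$$\big|\delta(DF/|DF|^2)\big|\le\frac{m|F|+2|D^2F|}{|DF|^2}.$$
By (2) and hypercontractivity, the right side is bounded in $L^4$. Cauchy–Schwarz and (11) finish the proof. ∎

## 4. Proof of Theorem 3

We differentiate $DF$ a further $m-1$ times, removing a part of low rank at each step. With very high probability, what remains is not much larger than at the previous step. At the end it has norm at least $d_r(f)$.

The first lemma is a projective version of Kane's strong anticoncentration lemma. The use of a random sphere and of Bézout's theorem is his [K].

**Lemma 4.1.** *Let $p\not\equiv0$ be a polynomial map of degree at most $\ell$, with $\ell\ge1$, from $\mathbb R^n$ to a Euclidean space. For independent standard Gaussian vectors $X,Y_1,\dots,Y_k$,*
$$\mathbb E\,\frac{|p(X)\wedge\partial_{Y_1}p(X)\wedge\dots\wedge\partial_{Y_k}p(X)|}{|p(X)|^{k+1}}\le\ell^k .$$

*Proof.* Let $G$ be an $n\times(k+1)$ standard Gaussian matrix. Put $\omega(u)=p(Gu)/|p(Gu)|$, on the open subset $O$ of the sphere $S^k$ where this is defined. If $e_1,\dots,e_k$ is an orthonormal tangent frame at $u$, then $(Gu,Ge_1,\dots,Ge_k)$ has the law of $(X,Y_1,\dots,Y_k)$. So the expectation in the lemma equals
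$$\mathbb E\,\frac1{|S^k|}\int_O\operatorname{Jac}\omega,\qquad\text{where }\operatorname{Jac}\omega=|\partial_{e_1}\omega\wedge\dots\wedge\partial_{e_k}\omega| .$$

Fix $G$, and let $\xi_1,\dots,\xi_k$ be independent standard Gaussian vectors in the target space. By the Kac–Rice (or Crofton) formula, the expected number of nondegenerate solutions $u\in O$ of $\langle\xi_i,\omega(u)\rangle=0$, $1\le i\le k$, is $\frac2{|S^k|}\int_O\operatorname{Jac}\omega$. These points are nondegenerate solutions of $k$ polynomial equations of degree at most $\ell$ together with $|u|^2=1$. By Bézout's theorem there are at most $2\ell^k$ of them. ∎

**Lemma 4.2.** *Let $U=p/w$, where $p$ is as above and $w\not\equiv0$ is a scalar polynomial. Let $X,Y_1,\dots,Y_{2k}$ be independent standard Gaussian vectors, and let $P$ be the orthogonal projection onto the span of $U(X),\partial_{Y_1}U(X),\dots,\partial_{Y_{2k}}U(X)$. Then, for $\lambda>0$,*
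$$\mathbb P\big(|(I-P)DU(X)|>\lambda|U(X)|\big)\le(44\ell/\lambda)^{k/2}.$$

The key point is that the exponent does not depend on the degree $\ell$.

*Proof.* Replacing $U$ by $p$ does not change $P$, and $(I-P)DU=(I-P)Dp/w$. So we may take $U=p$.

Let $P_i$ project onto the span of $p(X)$ and the first $i$ directional derivatives. Put $h_i=|(I-P_i)Dp(X)|$, which is nonincreasing in $i$. Let $\eta=\sqrt{\ell/\lambda}$, and call an index $i$ *bad* if
$$|(I-P_{i-1})Dp(X)Y_i|<\eta h_{i-1}.$$

For a nonzero matrix $A$, we have $\mathbb Ee^{-s|AY|^2/2}\le(s|A|^2)^{-1/2}$. Taking $s=(\eta|A|)^{-2}$ gives $\mathbb P(|AY|<\eta|A|)\le\sqrt e\,\eta$. By successive conditioning, the probability that at least $k$ indices are bad is at most $\binom{2k}k(\sqrt e\,\eta)^k$.

Otherwise there are $k$ indices $i_1<\dots<i_k$ that are not bad. The norm of a wedge product is the product of the distances of its factors to the spans of the preceding ones. Hence, at $X$,
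$$|p\wedge\partial_{Y_{i_1}}p\wedge\dots\wedge\partial_{Y_{i_k}}p|\ge|p|\,(\eta h_{2k})^k .$$
If $h_{2k}>\lambda|p(X)|$, the ratio in Lemma 4.1 for these indices exceeds $(\eta\lambda)^k$. By Markov's inequality and a union bound, this has probability at most $\binom{2k}k(\ell/(\eta\lambda))^k=\binom{2k}k\eta^k$.

The total is at most $(4\sqrt e\,\eta)^k\le(44\ell/\lambda)^{k/2}$. ∎

**Proof of Theorem 3.** Assume $\Delta:=d_r(f)>0$. Put
$$k=4q(m-1),\qquad\ell_j=m(4k+3)^{j-1},\qquad r_j=(2^{j-1}-1)(2k+1).$$
Then $r_{j+1}=2r_j+2k+1$ and $r_m\le r$.

For $1\le j\le m$, we construct random rational maps $U_j:\mathbb R^n\to(\mathbb R^n)^{\otimes j}$, independent of $X$, with two properties:

1. $U_j=p_j/w_j$, with $\deg p_j\le\ell_j$ and $w_j$ scalar.
2. $D^jF-U_j$ is a sum of $r_j$ split tensors whose factors are rational functions of $x$.

By the product rule, differentiation at most doubles the number of terms in such a sum. This device is used in the algebraic theory of partition rank [CM]. In particular, property 2 forces $U_j\not\equiv0$. Otherwise, differentiating $m-j$ times would write $m!f$ as a sum of at most $r_m$ split tensors, contradicting $\Delta>0$.

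Start with $U_1=DF$. Given $U_j$, choose fresh Gaussian directions $Y_1,\dots,Y_{2k}$. From $p_j,\partial_{Y_1}p_j,\dots,\partial_{Y_{2k}}p_j$, greedily select a maximal family that is linearly independent over the field of rational functions. Let $V$ be the matrix with these columns, and define
$$P=V(V^{\mathsf T}V)^{-1}V^{\mathsf T},\qquad U_{j+1}=(I-P)DU_j=(I-P)Dp_j/w_j .$$
Outside a proper algebraic set, $P$ is the projection of Lemma 4.2.

The matrix $\det(V^{\mathsf T}V)(I-P)$ is polynomial, of degree at most $2(2k+1)\ell_j$. This gives property 1. Next,
$$D^{j+1}F-U_{j+1}=D(D^jF-U_j)+P\,DU_j .$$
The first term is a sum of $2r_j$ split tensors. The second is a sum of at most $2k+1$ tensors $v\otimes a$, where $v$ is a column of $V$ and $a$ is a rational vector in the new slot. This gives property 2.

By property 2, $|U_m(X)|\ge m!\,\Delta\ge\Delta$ almost surely. So if $|DF(X)|<\Delta\lambda^{1-m}$, then $|U_{j+1}(X)|>\lambda|U_j(X)|$ for some $j<m$. Apply Lemma 4.2 to each $U_j$, conditionally on the earlier directions. With $b=44\ell_{m-1}$,
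$$\mathbb P\big(|DF|<\Delta\lambda^{1-m}\big)\le(m-1)(b/\lambda)^{k/2}.$$
Thus $W=\Delta/(b^{m-1}|DF|)$ satisfies $\mathbb P(W>s)\le(m-1)s^{-2q}$, which gives $\mathbb EW^q\le m$. Finally $b\le(44mq)^{m-1}$, so $mb^{m-1}\le(44mq)^{m^2}$. ∎

## 5. Arbitrary limits

The converse in Corollary 4 needs a lower bound that does not involve the norms of the factors in a decomposition, since these can be arbitrarily large. Lemma 2.3 provides one.

**Proposition 5.1.** *If $g\in(\mathbb R^n)^{\otimes m}$ and $d_r(g)=0$ for some $r\ge1$, then*
$$\mathbb Ee^{itg(X_1,\dots,X_m)}\ge\big(1+2^{m-2}t^2|g|^2/r\big)^{-2r}.$$

*Proof.* By continuity, assume that $g$ is a sum of $r$ split tensors. In the notation of Section 2, $g(Z_1,\dots,Z_{m-1})=\sum_{i\le r}u_i(Z)v_i(Z)$. Here each $u_i$ is a scalar multilinear form in a nonempty set of the $Z_j$, and each $v_i$ is a vector-valued polynomial. So $Q\le AB$, with $A=\sum|u_i(Z)|^2$ and $B=\sum|v_i(Z)|^2$.

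Apply Lemma 2.1, then integrate one variable of each $u_i$ and use Jensen's inequality:
$$\mathbb Ee^{-\lambda A}\ge\prod_i\mathbb Ee^{-\lambda|u_i(Z)|^2}\ge\prod_i(1+\lambda|u_i|^2)^{-1}.$$
Fix $\eta>0$. Since $B$ has moments of all orders, for large $s$ we have
$$L(s)\ge\mathbb Ee^{-s^{1+\eta}A}-\mathbb P(B>s^\eta)\ge c\,s^{-r(1+\eta)},$$
where $c>0$ depends on the decomposition. Since $\psi$ is nondecreasing and $\eta$ is arbitrary, (4) forces $\psi\le r$ everywhere.

Lemma 2.1 also gives $\psi(s)\le s|g|^2$. Hence $\psi(s)\le2s|g|^2/(1+s|g|^2/r)$, and so $L(s)\ge(1+s|g|^2/r)^{-2r}$. Conclude with (4) and the upper bound in Lemma 2.2. ∎

We also use the following elementary fact.

(∗) *If a law has a nonnegative characteristic function $\chi$ and a $C^{2k}$ density, then $\int t^{2k}\chi(t)\,dt<\infty$.*

To see this, convolve the density with a Gaussian of small variance, evaluate the $2k$-th derivative at $0$, and apply monotone convergence.

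**Proof of Corollary 4.** (i) By tightness, all Sobolev norms of $F_n$ are bounded. By Theorem 3, for each $q$, the variable $|D\langle\theta,F_n\rangle|^{-1}$ is bounded in $L^q$, uniformly in $|\theta|=1$ and large $n$.

Let $S=\langle\theta,F_n\rangle$, and let $G$ be a monomial in the coordinates of $F_n$. Malliavin integration by parts gives
$$\mathbb E[Ge^{isS}]=(is)^{-k}\,\mathbb E[e^{isS}\Theta^kG],\qquad\Theta G=\delta\big(G\,DS/|DS|^2\big).$$
The norm $\|\Theta^kG\|_1$ is controlled by Sobolev norms of $G$ and $S$ and by one negative moment of $|DS|$; see [ENP, §5.1]. Hence, for every $k$ and every multi-index $\gamma$, the characteristic functions satisfy $|\partial^\gamma\chi_n(t)|\le C_{k,\gamma}\langle t\rangle^{-k}$ for large $n$. These derivatives converge pointwise, by uniform integrability. Dominated convergence and Fourier inversion give superconvergence.

(ii) Let $f_n$ be the top kernel of $F_n$. The tensor $g_n$ is a block of $m!f_n$, and a block of a split tensor is split. So $m!\,d_r(f_n)\ge d_r(g_n)$. By (i), the rank condition implies superconvergence, which implies a smooth limiting density.

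Suppose that the rank condition fails for some $r$. Along a subsequence, we can replace $g_n$ by sums of $r$ split tensors without changing the limit law. Their norms are bounded, by tightness. Proposition 5.1 shows that the limit has characteristic function at least $(1+Ct^2)^{-2r}$. By (∗), it has no $C^{4r}$ density. ∎

## 6. Sharpness

Let the $X_{ij}$ be independent standard normal variables, and put
$$S_n=n^{-1/2}\sum_{i=1}^n\prod_{j=1}^mX_{ij}\in\mathcal W_m,\qquad\kappa_4(S_n)=\frac{3^m-3}n .$$

**The order $1/\kappa$.** Integrating out the $X_{i1}$ and applying Jensen's inequality gives $\mathbb Ee^{itS_n}\ge(1+t^2/n)^{-n/2}$. By (∗), the density of $S_n$ is not $C^{2k}$ when $2k\ge n$. Also $|DS_n(x)|=O(|x|)$ near the origin of $\mathbb R^{mn}$, so $|DS_n|^{-1}\notin L^{mn}$. Hence the order $1/\kappa$ is optimal in (1), (2) and Theorem 2(a).

**The linear rank.** Comparing (1) with Proposition 5.1 as $t\to\infty$ shows that the top kernel of $S_n$ has $d_r>0$ for $r<c_mn$. Since $|DS_n|^{-1}\notin L^{mn}$, the rank in Theorem 3 must grow at least linearly in $q$.

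**The range $\kappa^{-1/(4m-4)}$.** Let $\eta\to0$, take $n\ge\eta^{-4}$, and put
$$F=\sqrt{1-\eta^2}\,S_n+\eta\prod_{j=1}^mX_{0j}.$$
Then $\kappa_3=0$, $\kappa\asymp\eta^4$ and $\Lambda\asymp\eta^{-1/(m-1)}$. Fix $A>0$ with $A^2>m(2A)^{2/m}$, and set
$$x=A\eta^{-1/(m-1)},\qquad y=(2x/\eta)^{1/m}=(2A)^{1/m}\eta^{-1/(m-1)}.$$
For small $\eta$, if every $X_{0j}$ lies in $[y,y+1]$ and $|S_n|\le2$, then $F\in[x,3x]$. Therefore
$$\frac{\mathbb P(x\le F\le3x)}{\mathbb P(N>x)}\ge\frac34\,\phi(y+1)^m\,e^{x^2/2}\longrightarrow\infty .$$
So both ratios in Theorem 2(b) become unbounded when $c\Lambda$ is replaced by a sufficiently large constant multiple of $\Lambda$.
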